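\documentclass[12pt]{article}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand*{\TB}{\overline{tb}}
\newcommand*{\Z}{\mathbf Z}
\newcommand*{\F}{\mathbf F_2}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{A four-dimensional bound on the Thurston--Bennequin number, and alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the Thurston--Bennequin number of a link in terms of a spanning surface that can be reached from its own mirror image through a negative definite cobordism. The bound is sharp for checkerboard surfaces of alternating links, and it gives a proof of Tait's crossing number conjecture that uses no knot polynomial. It also survives concordances of the surface and right-handed twists along arbitrary unknots in its complement. We derive new lower bounds for the crossing number and the braid index.
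\end{abstract}

Upper bounds on the maximal Thurston--Bennequin number\footnote{We work in the standard contact $S^3$ and refer to \cite{etn} for the basic notions. Surfaces are compact and connected, have non-empty boundary, and need not be orientable. We write $\bar L$ for the mirror image of a link $L$, and $c(L)$, $\alpha(L)$, $b(L)$ for its crossing number, arc index and braid index.} $\TB$ come in two kinds. Those of the first kind are geometric: Bennequin's inequality \cite{ben}, its slice version \cite{slice}, and Plamenevskaya's bound by the Ozsv\'ath--Szab\'o invariant $\tau$ \cite{plam}. They are already far from sharp for the left-handed trefoil. Those of the second kind, such as the Kauffman bound \cite{congr} and the Khovanov bound \cite{khov}, rest on skein theory. By work of Tanaka \cite{tanaka}, Ng \cite{khov} and K\'alm\'an \cite{kal}, they determine $\TB$ for positive, alternating and, more generally, $+$adequate links. The answer is the writhe of a $+$adequate diagram minus the number of its state circles.

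For alternating links this formula is a strong statement. A grid diagram of size $\alpha$ gives Legendrian representatives of $L$ and $\bar L$ whose Thurston--Bennequin numbers add up to $-\alpha$ \cite{mat,arc}, and Bae and Park \cite{bp} showed that $\alpha(L)\le c(L)+2$ when $L$ is non-split. Thus
\begin{equation}\label{eq:arc}
-\TB(L)-\TB(\bar L)\le\alpha(L)\le c(L)+2,
\end{equation}
and the formula for $\TB$ implies Tait's conjecture that reduced alternating diagrams minimize crossing number. That conjecture was proved by Kauffman, Murasugi and Thistlethwaite \cite{kauf,mur,thist} with the Jones polynomial. Greene \cite{greene} and Kindred \cite{kind} have since found geometric proofs of Tait's other conjectures, but minimality among \emph{all} diagrams was left open by their methods. As far as we know, every proof of it so far depends on the Jones polynomial or one of its relatives.

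In this paper we obtain a bound that is sharp for alternating links from a bound of the first kind. The idea is to apply the latter not to the link, but to every simple closed curve on a spanning surface. This shows that the dividing set of the surface has to meet all curves often, and a lemma on binary codes turns that into a count of dividing arcs. Testing a dividing set against curves on a Seifert surface goes back to Kanda \cite{kanda}, and the role of definiteness is suggested by \cite{greene}. What lets us control all curves at once is that a checkerboard surface differs from its mirror image by twists of one sign.

The values of $\TB$ and of the crossing number for alternating links are, of course, known. The new results are Theorem \ref{thm:main} and its consequences for twisted surfaces and for the braid index, Corollaries \ref{cor:twist} and \ref{cor:braid}. We fall short of the transverse counterpart of the formula for $\TB$, which is the conjecture of Murasugi and Przytycki \cite{mp} on the braid index of alternating links. We confirm it only in special cases.

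If $\gamma$ is an oriented simple closed curve on a surface $F\subset S^3$, let $\gamma''$ be the boundary of a regular neighborhood of $\gamma$ in $F$, oriented parallel to $\gamma$. The \emph{surface framing} of $\gamma$ is $\fr(\gamma)=\frac12\lk(\gamma,\gamma'')\in\frac12\Z$. For $L=\partial F$, with any orientation, we put $\fr(L)=\lk(L,L')$, where $L'$ is the push-off of $L$ into $F$. This is $0$ if $F$ is a Seifert surface for $L$. Given a finite list $A$ of linear functionals on a vector space over $\F$, we write $|A|$ for its length and $|x|_A$ for the number of its members that are non-zero at $x$.

\begin{definition}\label{def:cob}
A \emph{negative cobordism} from an embedding $f_0\colon F\to S^3$ to an embedding $f_1\colon F\to S^3$ consists of a smooth, compact, connected, oriented $4$--manifold $W$ with $\partial W=-S^3\sqcup S^3$ and $b_1(W)=b_2^+(W)=0$, together with an embedding $F\times[0,1]\to W$ that meets $\partial W$ exactly in $f_0$ and $f_1$.

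By Donaldson's theorem \cite{don}, $H_2(W)$ modulo torsion has a basis $\{e_j\}$ with $e_i\cdot e_j=-\delta_{ij}$, unique up to signs and order. The intersection numbers $\lambda_j(\gamma)=[\gamma\times[0,1]]\cdot e_j$ define homomorphisms $\lambda_j\colon H_1(F)\to\Z$. Reducing them modulo $2$ and discarding those that become zero, we get a list $M$ of functionals on $H_1(F;\F)$. We call $M$ the \emph{code} of the cobordism and $|M|$ its \emph{weight}.
\end{definition}

A concordance of surfaces in $S^3\times[0,1]$ is a negative cobordism of weight $0$. For another example, let $U$ be an unknot disjoint from $F$ and attach a $(-1)$--framed $2$--handle to $S^3\times[0,1]$ along $U$. This gives a negative cobordism from $F$ to the surface obtained by a right-handed full twist along $U$. Here $\lambda(\gamma)=\pm\lk(\gamma,U)$, so the weight is $1$ if $U$ links some curve on $F$ an odd number of times, and $0$ otherwise. When cobordisms are stacked, their codes are concatenated.

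\begin{definition}\label{def:right}
Let $\rho$ be a reflection of $S^3$. A surface $F\subset S^3$ is \emph{right-handed with code $M$} if there is a negative cobordism with code $M$ from $\rho|_F$ to the inclusion of $F$.
\end{definition}

Let $D$ be a connected, reduced, alternating diagram with $c$ crossings and writhe $w$. One of its two checkerboard surfaces, call it $F_D$, consists of discs in the projection sphere joined by bands with one right-handed half twist each. The regions of the other color are bounded by the circles of the state $s_+(D)$ of \cite{kal}. The spine of $F_D$ is a connected plane graph $G$ with $c$ edges, and $G$ has no bridges because $D$ is reduced.

The surface $F_D$ is right-handed. To see this, let $\rho$ be reflection in the projection sphere, so that it fixes the discs. Near a band, choose coordinates $(t,\zeta)\in[0,1]\times\mathbf C$ in which $\rho$ is complex conjugation and the band is $(t,u)\mapsto(t,ue^{\pi it})$ with $u$ real. The mirror image of the band is $(t,u)\mapsto(t,ue^{-\pi it})$. The right-handed full twist $(t,\zeta)\mapsto(t,e^{2\pi it}\zeta)$ carries it back to the original, point by point. So $c$ twists take $\rho|_{F_D}$ to the inclusion. The functional $\lambda_e$ of the twist at an edge $e$ counts algebraically how often a curve runs over $e$, and it is non-zero modulo $2$ since $e$ is not a bridge. Thus the code of $F_D$ is the list of the edges of $G$, and we have
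\begin{equation}\label{eq:checker}
|M|=c,\qquad b_1(F_D)+1=|s_+(D)|,\qquad \fr(\partial F_D)=w+c.
\end{equation}
The second equation is Euler's formula for $G$. The third holds because each band adds half a twist to the blackboard framing of each of its two sides.

\begin{remark}\label{rem:closed}
Suppose that $F$ is right-handed with code $M$, and that there is a negative cobordism with code $M_1$ from $F$ to $F'$. If we identify both boundary spheres with their mirror images by $\rho$ and read the cobordism backwards, the same oriented manifold becomes a negative cobordism from $\rho(F')$ to $\rho(F)$. Stacking $\rho(F')\to\rho(F)\to F\to F'$, we see that $F'$ is right-handed. Its code consists of $M$ and two copies of $M_1$.
\end{remark}

\begin{theorem}\label{thm:main}
Let the oriented link $L$ bound a right-handed surface $F$ with code $M$.
\begin{enumerate}
\item[(a)] We have $\TB(L)\le\fr(L)-b_1(F)-|M|-1$.
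\end{enumerate}
Suppose in addition that $F$ is a Seifert surface for $L$.
\begin{enumerate}
\item[(b)] We have $\alpha(L)\ge|M|+2$. If $L$ is non-split, then $c(L)\ge|M|$.
\item[(c)] Let $V\ne0$ be a subspace of $H_1(F;\F)$. Let $J$ be a sublist of $M$, no member of which vanishes identically on $V$, such that $2|x|_J\le|x|_M$ for all $x\in V$. Then $b(L)\ge|J|+1-\codim V$.
\end{enumerate}
\end{theorem}

\begin{proof}
The four-dimensional input is the following inequality. If $\gamma$ is any simple closed curve on $F$, then every Legendrian knot of the same type as $\gamma$ satisfies
\begin{equation}\label{eq:curve}
tb\le\fr(\gamma)-\tfrac12\sum_j|\lambda_j(\gamma)|-1.
\end{equation}
This is Lemma \ref{lem:curve}. We will also need Lemma \ref{lem:code}, on binary codes. Both are proved below, independently of the present argument.

Let $\Lambda$ be a Legendrian representative of $L$, and move $F$ so that $\partial F=\Lambda$. Each component of $\Lambda$ is parallel to a curve in the interior of $F$. So by \eqref{eq:curve}, the contact planes twist negatively with respect to $F$ along every component. The total twisting is $-n$, where
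\[n=\fr(L)-tb(\Lambda).\]

We use two facts from convex surface theory \cite{gir}, \cite[Proposition 3.1 and Theorem 3.7]{honda}. First, an isotopy fixing $\Lambda$ makes $F$ convex. Its dividing set $\Gamma$ is then a properly embedded $1$--manifold with $2n$ endpoints, which meets every component of $\Lambda$. Second, let $\gamma$ be a simple closed curve transverse to $\Gamma$ that is \emph{non-isolating}, meaning that every component of $F\setminus(\Gamma\cup\gamma)$ borders on $\Gamma$. Then an isotopy of $F$ makes $\gamma$ Legendrian, with $tb=\fr(\gamma)-\frac12|\gamma\cap\Gamma|$.

When $F$ is non-orientable, convexity means that $F$ is transverse to a contact vector field defined up to sign, as in \cite{dp}. The two facts then have the same proofs. For the first, choose arcs that cut $F$ into a disc and make them Legendrian with negative twisting. Put $F$ in standard form along these arcs and along $\Lambda$, and perturb the remaining disc as usual. For the second, a neighborhood of $F$ is the quotient of a vertically invariant neighborhood of its orientation double cover, by an involution that exchanges the positive and negative regions. One constructs the required characteristic foliation on the positive region and transfers it by the involution. The Moser argument in Giroux's flexibility theorem is equivariant, so it descends to $F$.

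Combining the second fact with \eqref{eq:curve}, we find that every non-isolating curve satisfies
\begin{equation}\label{eq:meet}
|\gamma\cap\Gamma|\ge\sum_j|\lambda_j(\gamma)|+2.
\end{equation}

We claim that $\Gamma$ cuts $F$ into discs. Let $R$ be one of the pieces. Every boundary circle of $R$ contains a part of $\Gamma$, because $\Gamma$ meets every component of $\Lambda$. If $R$ has at least two boundary circles, let $\gamma\subset R$ be parallel to one of them. If it has only one and is not a disc, let $\gamma$ be a non-separating curve in $R$. In either case $\gamma$ is non-isolating and disjoint from $\Gamma$, contrary to \eqref{eq:meet}. This proves the claim. It follows that $\Gamma$ has no closed component, since the discs adjacent to such a component would form a closed surface. So $\Gamma$ consists of $n$ arcs, and $F$ deformation retracts to the dual graph $H$, which has a vertex for each disc and an edge for each arc.

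Let $E$ be the list of the $n$ functionals on $H_1(F;\F)=H_1(H;\F)$ given by the edges of $H$. A non-zero class $x$ is an edge-disjoint union of cycles $\gamma_1,\ldots,\gamma_r$ of $H$, with $r\ge1$. Each $\gamma_i$ is a simple closed curve on $F$. It meets $\Gamma$ once for each of its edges, so it is non-isolating. If $\lambda_j$ is odd on $x$, then it is non-zero on some $\gamma_i$. Adding up \eqref{eq:meet} over the $\gamma_i$ therefore gives
\begin{equation}\label{eq:code}
|x|_E\ge|x|_M+2\qquad\text{for all }x\ne0.
\end{equation}
If $b_1(F)\ge1$, Lemma \ref{lem:code} with $t=2$ yields $n\ge|M|+b_1(F)+1$. If $F$ is a disc, then $M$ is empty and the same inequality just says that $n\ge1$. This proves (a).

From now on $F$ is a Seifert surface, so $\fr(L)=0$. Bennequin's inequality for the mirror image gives $\TB(\bar L)\le-\chi(F)=b_1(F)-1$. Adding this to (a) and using \eqref{eq:arc}, we obtain (b).

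For (c), represent $L$ as the closure of a braid with $b=b(L)$ strands and exponent sum $e$. This is a transverse link with self-linking number $e-b$. Let $\Lambda$ be a Legendrian approximation of it, so that $tb(\Lambda)-r(\Lambda)=e-b$, and apply the discussion above to $\Lambda$. The discs of $F\setminus\Gamma$ now have signs, which alternate across $\Gamma$. Say that $n_+$ of them are positive and $n_-$ are negative. Then $tb(\Lambda)=-n$ and $\chi(F)=n_++n_--n$, while $r(\Lambda)=n_+-n_-$ by \cite{kanda}. Hence
\[e-b=\chi(F)-2n_+.\]
Bennequin's inequality for the mirror braid reads $-e-b\le-\chi(F)$. Adding the two, we get $b\ge n_+$.

Choose one edge of $H$ at each negative vertex, and let $E'$ be the list of the remaining edges. Then
\[|E'|=n-n_-=n_++b_1(F)-1.\]
A class $x$ contains an even number of edges at each negative vertex, and at most one of these was chosen. So at least half of the edges of $x$ belong to $E'$. For non-zero $x\in V$, the inequality \eqref{eq:code} now gives
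\[|x|_{E'}\ge\tfrac12|x|_E\ge\tfrac12|x|_M+1\ge|x|_J+1.\]
Lemma \ref{lem:code}, applied on $V$ with $t=1$, shows that $|E'|\ge|J|+\dim V$. Therefore $b\ge n_+\ge|J|+1-\codim V$.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $\gamma$ be a simple closed curve on a right-handed surface, and write $\lambda_j=\lambda_j(\gamma)$. Then
\[2\fr(\gamma)=\sum_j\lambda_j^2\qquad\text{and}\qquad4\tau(\gamma)\le\sum_j\bigl(\lambda_j^2-|\lambda_j|\bigr).\]
In particular, every Legendrian knot of the same type as $\gamma$ satisfies \eqref{eq:curve}.
\end{lemma}

\begin{proof}
The annulus $A=\gamma\times[0,1]\subset W$ joins $\rho(\gamma)$ to $\gamma$. Its class in $H_2(W,\partial W)\cong H_2(W)$ has square $-\sum\lambda_j^2$. The surface $A''=\gamma''\times[0,1]$ is disjoint from $A$ and represents $2[A]$. So the linking numbers at the two ends are related by
\[\lk(\gamma,\gamma'')-\lk(\rho(\gamma),\rho(\gamma''))=-[A]\cdot[A'']=2\sum_j\lambda_j^2.\]
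Reflection reverses linking numbers, so the left side is $4\fr(\gamma)$. This is the first claim.

Ozsv\'ath and Szab\'o \cite[Theorem 1.1]{os} proved the following (see \cite{hr} for versions in cobordisms). Let $X$ be a smooth, compact, oriented $4$--manifold with $\partial X=S^3$ and $b_1(X)=b_2^+(X)=0$, and let $\Sigma\subset X$ be an oriented surface bounded by a knot $K\subset S^3$. Then
\[2\tau(K)+|[\Sigma]|+[\Sigma]\cdot[\Sigma]\le2g(\Sigma),\]
where $|[\Sigma]|$ is the $\ell^1$--norm with respect to a diagonalizing basis.

Remove from $W$ a neighborhood of an arc $\{p\}\times[0,1]\subset A$. What remains is such a manifold $X$, and $A$ becomes a disc in $X$. The boundary of this disc is the connected sum of $\gamma$ and the mirror image of $\rho(\gamma)$, that is, of two copies of $\gamma$ up to orientation. As $\tau$ is additive and does not depend on the orientation of a knot, we get $4\tau(\gamma)+\sum|\lambda_j|-\sum\lambda_j^2\le0$. This is the second claim. Finally, \eqref{eq:curve} follows from the two claims and Plamenevskaya's inequality $tb+|r|\le2\tau-1$ \cite{plam}.
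\end{proof}

The next lemma is close to the known inequalities between the Newton radius and the covering radius of a binary code; cf.\ \cite{gk}.

\begin{lemma}\label{lem:code}
Let $V$ be a vector space of dimension $d\ge1$ over $\F$. Let $A$ and $B$ be finite lists of linear functionals on $V$, with no member of $B$ equal to zero. Suppose that $t\ge1$ and that $|x|_A\ge|x|_B+t$ for all $x\ne0$. Then $|A|\ge|B|+d+t-1$.
\end{lemma}

\begin{proof}
We may discard the zero members of $A$. If a functional occurs in both lists, we may remove one copy from each, which affects neither the hypothesis nor the conclusion. So assume that the lists have no member in common.

If $d=1$ and $x$ is the non-zero vector, then $|A|=|x|_A\ge|x|_B+t=|B|+t$. If $d>1$, pick a member $\chi$ of $A$, which is non-empty by hypothesis. Remove $\chi$ from $A$ and restrict both lists to $\ker\chi$. The hypothesis on $|x|_A$ continues to hold there. Over $\F$, the only non-zero functional that vanishes on $\ker\chi$ is $\chi$ itself, so no member of $B$ becomes zero. By induction, $|A|-1\ge|B|+(d-1)+t-1$.
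\end{proof}

We first recover the known results on alternating links.

\begin{corollary}\label{cor:tait}
Let $D$ be a connected, reduced, alternating diagram of $L$ with $c$ crossings and writhe $w$. Then $\TB(L)\le w-|s_+(D)|$. Moreover, $\alpha(L)=c+2$, and every diagram of $L$ has at least $c$ crossings.
\end{corollary}

\begin{proof}
The first claim is Theorem \ref{thm:main}(a) with the values \eqref{eq:checker}. For the mirror diagram, the two colors of regions exchange roles. Since $D$ has $c+2$ regions in all, adding the two bounds gives $-\TB(L)-\TB(\bar L)\ge c+2$. The link $L$ is non-split by Menasco's theorem \cite{men}, so \eqref{eq:arc} yields
\[c+2\le\alpha(L)\le c(L)+2\le c+2.\qedhere\]
\end{proof}

Equality must then hold in the bound on $\TB$ as well, in agreement with the fronts constructed in \cite{khov}. The proof has used convex surfaces, the invariant $\tau$, and the geometric arguments of \cite{bp} and \cite{men}, but no skein relation. The gain from this is that we may now change the link drastically, and no diagram of the result is needed.

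\begin{corollary}\label{cor:twist}
Let $D$ and $L$ be as in Corollary \ref{cor:tait}. Let $F'$ be obtained from $F_D$ by any sequence of concordances and of right-handed full twists along unknots disjoint from the current surface. Suppose that $p$ of these unknots link some curve on the current surface an odd number of times. Then $L'=\partial F'$ satisfies
\[\TB(L')-\fr(L')\le\TB(L)-\fr(L)-2p.\]
If $F_D$ is orientable, then $\alpha(L')\ge c+2p+2$, and $c(L')\ge c+2p$ provided that $L'$ is non-split.
\end{corollary}

\begin{proof}
By Remark \ref{rem:closed}, $F'$ is right-handed and its code has length $c+2p$. Apply parts (a) and (b) of Theorem \ref{thm:main}, and recall that (a) is an equality for $L$. For (b) we orient $L'$ as the boundary of $F'$, which does not affect $\alpha$ or the crossing number.
\end{proof}

All three bounds are attained when the unknots encircle single bands of $F_D$, because then $L'$ is again alternating. The point of the corollary is that the unknots, and the concordances between the twists, can be arbitrarily complicated.

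We turn to the braid index. Let $D$ be a connected, reduced, special alternating diagram. After passing to the mirror image if necessary, its crossings are negative, $F_D$ is its Seifert surface, and $G$ is its Seifert graph. Write $s$ for the number of vertices of $G$. Murasugi and Przytycki \cite{mp} proved that
\begin{equation}\label{eq:mp}
b(L)\le s-|S|
\end{equation}
whenever $S$ is a set of edges that contains \emph{fewer than} half of the edges of every cycle.\footnote{This description of their index, valid for bipartite graphs, is due to Traczyk; see \cite{mp} and \cite{sto}.} They conjectured that equality holds for the largest such $S$. Following Frank \cite{frank}, call a set of edges a \emph{join} if it contains \emph{at most} half of the edges of every cycle, and let $\mu(G)$ be the maximal size of a join. Theorem \ref{thm:main} shows that joins bound the braid index from the opposite side.

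\begin{corollary}\label{cor:braid}
In this situation, $b(L)\ge\mu(G)+1$. More generally, if $G_1,\ldots,G_q$ are edge-disjoint subgraphs of $G$ without bridges, then
\[b(L)\ge1-b_1(G)+\sum_{i=1}^q\bigl(b_1(G_i)+\mu(G_i)\bigr).\]
If $L'$ and $p$ are as in Corollary \ref{cor:twist}, and $L'$ is oriented as the boundary of $F'$, then $b(L')\ge\mu(G)+p+1$.
\end{corollary}

\begin{proof}
Let $V$ be the direct sum of the spaces $H_1(G_i;\F)$, and let $J$ be the union of maximal-size joins of the $G_i$. No edge of $J$ vanishes on $V$, because the $G_i$ have no bridges. Every element of $V$ is an edge-disjoint union of cycles of the $G_i$, so at most half of its edges are in $J$. Theorem \ref{thm:main}(c) gives the displayed inequality, and the first claim is the case $G_1=G$.

The code of $F'$ consists of the edges of $G$ and $p$ pairs of equal functionals. For the last claim, take $V=H_1(F';\F)$, and let $J$ consist of a maximal-size join of $G$ and one member of each pair.
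\end{proof}

Suppose that every edge of $G$ is parallel to some other edge, and take the $G_i$ to be the parallel classes. Then $b_1(G_i)+\mu(G_i)$ is the number of edges of $G_i$, and we get $b(L)=s$. This is the special alternating case of a theorem that Diao, Hetyei and Liu \cite{dhl} proved with the HOMFLY polynomial. In the next example, by contrast, $G$ may have no multiple edges at all.

\begin{example}\label{ex:bond}
Take any connected plane graph without bridges, and split its vertices into two non-empty sets that both span connected subgraphs. Subdivide each of the $o$ edges between the two sets into a path of odd length, where length one is allowed. Subdivide every other edge into a path of even length. The result is a bipartite plane graph $G$, say with $c$ edges, and we claim that its special alternating link has
\[b(L)=\frac{c-o}2+2.\]

Select half of the edges of each even path, and half of the edges, rounded down, of each odd path. Call this set $J_0$, so that $|J_0|=(c-o)/2$. Every cycle uses an even number of odd paths. Therefore $J_0$ remains a join if we add one more edge of one odd path, and Corollary \ref{cor:braid} gives $b(L)\ge(c-o)/2+2$.

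For the reverse inequality, choose spanning trees of the two connected subgraphs. Let $k$ be the number of even paths that come from edges outside these trees, and obtain $S$ from $J_0$ by omitting one edge in each of these $k$ paths. Every cycle uses either one of these paths or at least two odd paths, so fewer than half of its edges are in $S$. Since $b_1(G)=k+o-1$, we have $s=c-k-o+2$, and \eqref{eq:mp} gives $b(L)\le s-|S|=(c-o)/2+2$.

Thus the Murasugi--Przytycki conjecture holds for all of these links. For instance, the pretzel knot $P(3,3,3)$ has $c=9$ and $o=3$, hence braid index $5$.
\end{example}

Two things remain out of reach. In general we cannot close the gap between Corollary \ref{cor:braid} and \eqref{eq:mp}. Also, our argument does not extend to all $+$adequate links, because when state circles are nested, reflection changes the order in which their discs are stacked, and twisting the bands does not undo this.

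\end{document}
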